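\documentclass[aps,prl,onecolumn,nofootinbib]{revtex4-2}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newcommand{\ep}[1]{\mathrm{e}^{#1}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheoremstyle{prltheorem}
{0.5\baselineskip}{0.5\baselineskip}{\normalfont}{}
{\itshape}{}{0.5em}
{\thmname{#1}\thmnumber{ #2}\thmnote{ (#3)}---}
\theoremstyle{prltheorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
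\newtheorem{proposition}{Proposition}

\begin{document}

\title{Fractional Hall Index of Laughlin States on All Cylinders and in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bachmann, Schraven, Shapiro and Warzel showed that, on a sufficiently thin cylinder, exactly $q$ flux quanta are needed to return the Laughlin state at filling $1/q$ to its selection sector, and that the associated many-body index is one. We remove the thinness assumption and prove the same statement in two dimensions. For every odd $q$, it holds on cylinders of any radius, and for almost every pure component of every planar thermodynamic limit of the Laughlin state on the sphere. No spectral gap, clustering or plasma screening is assumed. At filling $1/3$, we deduce from a recent gap theorem that the planar limits are themselves pure.
\end{abstract}

\maketitle

In Laughlin's pump~\cite{L81}, the charge that leaves a puncture when one flux quantum is threaded through it equals $2\pi\sigma_{\rm H}$ in natural units. For the Laughlin state at filling $1/q$~\cite{L83} this charge should be $1/q$, so that only multiples of $q$ flux quanta can have the effect of a local operation~\cite{TW}. General quantization theorems for interacting systems rest on a spectral gap together with an assumption on the ground states or their excitations~\cite{HM,KS,BBDF,Drouot}.

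Bachmann, Schraven, Shapiro and Warzel~\cite{BSSW} derived the value $1/q$ from the wavefunction alone, as the index of a pair of pure states~\cite{BST}. Their proof uses an expansion around the Tao--Thouless product state~\cite{SW} and requires a sufficiently thin cylinder. That regime is essentially one-dimensional: on a thin torus, the state at filling $1/3$ is quasi-adiabatically connected to a product state~\cite{LNSWY}. The extension beyond thin cylinders is left open in~\cite{BSSW}.

In this Letter we prove both theorems of~\cite{BSSW} for every cylinder radius and in the infinite plane. For cylinders, the proof is a short deduction from a theorem of Jansen~\cite{Jansen}. The plane is our main result and needs a different method. We compare an electron hole with $q$ flux quanta on the sphere by means of relative entropy, and then construct flux insertion as a M{\o}ller operator. The argument does not need to know whether the state is a liquid or a crystal, and it covers every odd $q$.

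%%%%%%%%%%%%%
\paragraph{The index of a pair of states.}
Let $\caA$ be the CAR algebra over $\ell^2(\bbZ)$, with generators $c_j$ and $n_j=c_j^*c_j$. The gauge action and the orbital shift are
\[
\rho_\phi(c_j)=\ep{-\iu\phi}c_j,\qquad \tau(c_j)=c_{j-1}.
\]
Two pure states are in the same selection sector, written $\omega_1\sim\omega_2$, if $\omega_2=\omega_1(W^*\cdot W)$ for a unitary $W\in\caA$. Equivalently, $\omega_2$ is given by a unit vector $\eta$ in the GNS space of $\omega_1$.

Suppose that both states are gauge invariant. Let $\Omega$ be the GNS vector of $\omega_1$, and define the charge $Q$ by $\ep{\iu\phi Q}A\Omega=\rho_\phi(A)\Omega$. Then $Q\eta=-n\eta$ for an integer $n$, and the index of~\cite{BST} is
\[
\ind(\omega_1,\omega_2)=\iu\frac{\dd}{\dd\phi}\omega_1\bigl(W^*\rho_\phi(W)\bigr)\Big|_{\phi=0}=n .
\]
It is additive, and invariant under automorphisms commuting with $\rho_\phi$. The definition in~\cite{BST} asks that $\rho_\phi(W)$ be differentiable, and this can always be arranged. Indeed, Kadison's transitivity theorem gives $B=B^*\in\caA$ that preserves the span of $\Omega,\eta$ and satisfies $\ep{\iu B}\Omega=\eta$. Keeping only the components of $B$ of charge $0,\pm n$ does not change its action on that span.

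Fix an odd $q\geq3$. We say that $\omega$ \emph{has Hall index $1/q$} if it is pure and gauge invariant, and
\begin{equation}\label{eq:H}
\omega\circ\tau^k\sim\omega\iff k\in q\bbZ,
\qquad
\ind(\omega,\omega\circ\tau^k)=\frac kq\quad\text{for }k\in q\bbZ .
\end{equation}
These are the conclusions of Theorems~1 and~2 of~\cite{BSSW}. With the conductance defined by the pumped charge, as it is there, they give $2\pi\sigma_{\rm H}(\omega)=1/q$. Only the case $k=q$ needs to be checked.

\begin{lemma}\label{lem:red}
Let $\omega$ be pure and gauge invariant. If $\omega\circ\tau^q$ is given by a vector of charge $-1$ in the GNS space of $\omega$, then $\omega$ has Hall index $1/q$.
\end{lemma}

\begin{proof}
The integers $k$ with $\omega\circ\tau^k\sim\omega$ form a subgroup $d\bbZ$ that contains $q$, with $d>0$. On this subgroup, $k\mapsto\ind(\omega,\omega\circ\tau^k)$ is a homomorphism into $\bbZ$, by additivity and invariance. Its value at $q$ is $1$, so $d=q$.
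\end{proof}

%%%%%%%%%%%%%
\paragraph{Flux piercing on cylinders and in the plane.}
Expand
\[
\prod_{1\leq i<j\leq N}(z_j-z_i)^q=\sum_{0\leq\mu_1<\dots<\mu_N}a_\mu\det\bigl(z_i^{\mu_j}\bigr).
\]
The root $\lambda_j=q(j-1)$ has $a_\lambda=1$. The geometry enters through the squared norm $h_m$ of the orbital $z^m$. The Laughlin vector and its state are
\begin{equation}\label{eq:Psi}
\Psi_N=\sum_\mu a_\mu\prod_{j=1}^N\Bigl(\frac{h_{\mu_j}}{h_{\lambda_j}}\Bigr)^{1/2}c^*_{\mu_1}\cdots c^*_{\mu_N}|{\rm vac}\rangle,
\qquad
\omega_N(A)=\frac{\av{\Psi_N,A\Psi_N}}{\|\Psi_N\|^2}.
\end{equation}
On a cylinder whose radius is $1/\gamma$ magnetic lengths, $h_m=\ep{\gamma^2m^2}$.

\begin{theorem}[Cylinders]\label{thm:cyl}
For every $\gamma>0$, the states $\omega_N$ converge weak-$*$ to a state with Hall index $1/q$.
\end{theorem}

On Haldane's sphere~\cite{Haldane} with $M=q(N-1)$ flux quanta, $h_m=m!\,(M-m)!$ for $0\leq m\leq M$. After the rescaling $z\to z/\sqrt M$, the orbitals $z^m(1+|z|^2)^{-M/2}$ converge, up to normalization, to the planar orbitals $z^m\ep{-|z|^2/2}$. We call any weak-$*$ limit point of the spherical states $\omega_N$ a \emph{planar Laughlin state}. Such states exist by compactness. They fill the whole plane homogeneously, with $\omega(n_m)=1/q$ for all $m\geq0$. A flux $t$ at the origin multiplies the planar orbitals by $|z|^t$. At $t=1$ this turns orbital $m$ into orbital $m+1$, up to normalization and gauge, so flux insertion is again represented by $\tau$.

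A planar Laughlin state need not be pure. For large $q$ one expects a mixture of crystals. We therefore consider \emph{pure decompositions} $\omega=\int\omega'\,P(\dd\omega')$, where $P$ is a Borel probability measure carried by the pure states. They exist by Choquet's theorem~\cite{BR}.

\begin{theorem}[Plane]\label{thm:plane}
Let $q\geq3$ be odd, let $\omega$ be any planar Laughlin state, and let $P$ be any pure decomposition of $\omega$. Then $P$-almost every $\omega'$ has Hall index $1/q$. In particular, if $\omega$ is pure, then $\omega$ has Hall index $1/q$.
\end{theorem}

Gauge invariance of the components is part of the conclusion. So is the fact that $q$ flux quanta return each component to its own sector, and do not merely permute the components.

At filling $1/3$ no decomposition is needed. The next theorem uses the spectral gap established in the preprint~\cite{Gap}. Nothing else in this Letter depends on that work.

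\begin{theorem}[Filling $1/3$]\label{thm:third}
For $q=3$, every planar Laughlin state is pure, and hence has Hall index $1/3$.
\end{theorem}

%%%%%%%%%%%%%
\paragraph{Topological invariance.}
The stability properties noted in~\cite{BSSW} follow from~\eqref{eq:H} and the general properties of the index, so they now apply in these geometries too. If $\omega$ has Hall index $1/q$, then so does $\omega\circ\alpha$ for any automorphism $\alpha$ that commutes with $\rho_\phi$ and $\tau$. So does any gauge-invariant pure state $\omega'\sim\omega$, because the first and last terms cancel in
\[
\ind(\omega',\omega'\circ\tau^q)=\ind(\omega',\omega)+\ind(\omega,\omega\circ\tau^q)+\ind(\omega\circ\tau^q,\omega'\circ\tau^q).
\]

%%%%%%%%%%%%%
\paragraph{Orbital expansion and its main properties.}
Let $\caA_+\subset\caA$ be generated by the $c_j$ with $j\geq0$. A positive functional that vanishes on all $n_j$ with $j<0$ is determined by its restriction to $\caA_+$, as one sees by normal ordering. This applies to our states and to all functionals that they dominate, so we may work on $\caA_+$.

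Put $d_k(\mu)=\sum_{j\leq k}(\mu_j-\lambda_j)$. We use two known properties of the coefficients~\cite{DGIL,JLS}. If $a_\mu\neq0$, then:
\begin{itemize}
\item[(S)] $d_k(\mu)\geq0$ for all $k$, and $d_N(\mu)=0$.
\item[(F)] If $d_k(\mu)=0$, then $\mu_k\leq q(k-1)$, $\mu_{k+1}\geq qk$, and $a_\mu=a_{(\mu_1,\dots,\mu_k)}\,a_{(\mu_{k+1}-qk,\dots,\mu_N-qk)}$.
\end{itemize}
Both follow by scaling $z_1,\dots,z_k$ to zero and reading off the lowest order term.

On the cylinder we need one more input. Jansen~\cite[Sec.~5]{Jansen}, building on~\cite{JLS,AJJ}, proved that the renewal process associated with (F) has finite mean at every radius. That is, for every $\gamma>0$ there is $r>0$ such that
\begin{equation}\label{eq:Jansen}
p_N:=r^N\|\Psi_N\|^2\longrightarrow p_\infty\in(0,\infty).
\end{equation}
She also showed that the $q$ translates of the two-sided bulk state are disjoint. Here we need the half-infinite state, its purity and its index.

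\begin{proof}[Proof of Theorem~\ref{thm:cyl}]
Let $\omega$ be a limit point, with GNS vector $\Omega$. Let $E_k\in\caA_+$ project onto the configurations that have exactly $k$ particles in $[0,qk)$ and satisfy $d_k=0$. The Gaussian weight in~\eqref{eq:Psi} does not change when a block of $\mu$ and a block of $\lambda$ with equal sums are shifted together. By (F), $E_k\Psi_N$ is therefore the concatenation of $\Psi_k$ with the translate of $\Psi_{N-k}$ by $qk$. With~\eqref{eq:Jansen} we get
\begin{equation}\label{eq:ren}
\omega(E_kAE_k)=p_k\,\omega_k(A)\qquad\text{for $A$ supported in }[0,qk).
\end{equation}
In particular, $\omega(E_k)=p_k$ and $\omega(E_jE_k)=p_jp_{k-j}$ for $j<k$. Expanding the squared norm gives
\begin{equation}\label{eq:LLN}
\frac1n\sum_{k\leq n}E_k\Omega\longrightarrow p_\infty\Omega .
\end{equation}

Call a monomial $A\in\caA_+$ neutral if it conserves both $\sum_m n_m$ and $\sum_m mn_m$. A neutral $A$ commutes with $E_k$ for large $k$. Hence $p_\infty\omega(A)=\lim_n n^{-1}\sum_{k\leq n}p_k\omega_k(A)$, which does not depend on the limit point. All other monomials have zero expectation in every $\omega_N$. Thus $\omega_N\to\omega$.

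To prove purity, let $0\leq\omega'\leq\omega$, so that $\omega'=\av{\Omega,Z\,\cdot\,\Omega}$ with $Z$ in the commutant. The state $\omega_k$ is pure on the algebra of $[0,qk)$. So~\eqref{eq:ren} gives $\omega'(AE_k)=\omega_k(A)\omega'(E_k)$ for neutral $A$ and large $k$. Averaging with~\eqref{eq:LLN} yields $\omega'(A)=\omega(A)\omega'(1)$.

For the other monomials, let $\Pi$ be the joint spectral projection of the $n_m$ onto infinite configurations with $\liminf_k d_k=0$. By~\eqref{eq:LLN}, almost surely infinitely many $E_k$ equal one. Then~\eqref{eq:ren} and (S) give $\Pi\Omega=\Omega$. A monomial $A$ that changes the particle number turns the value $\liminf_k d_k=0$ into $\pm\infty$. One that changes only $\sum_m mn_m$ turns it into a nonzero integer. In both cases $\Pi A\Pi=0$, so $\omega'(A)=0$. Hence $\omega'=\omega'(1)\,\omega$, and $\omega$ is pure.

Finally, as observed in~\cite{BSSW}, $c_0\Psi_N$ is the translate of $\Psi_{N-1}$ by $q$. Thus $\omega(c_0^*Ac_0)=r\,\omega(\tau^q(A))$, and Lemma~\ref{lem:red} applies to the vector $r^{-1/2}c_0\Omega$.
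\end{proof}

%%%%%%%%%%%%%
\paragraph{Two estimates on the sphere.}
From now on the geometry is spherical, $N\geq3$, and $C$ denotes constants that depend only on $q$. Write $\Psi=\Psi_N/\|\Psi_N\|$, let $\av\cdot$ be its expectation, and put $\tilde X=X-\av X$. We denote second quantization by $\dG$, so that $\dG(f)=\sum_mf(m)n_m$ for a function $f$. Operators that are diagonal in the occupation basis are treated as random variables.

The vector $\Psi$ is an $SU(2)$ singlet~\cite{Haldane}. It is annihilated by
\[
J_+=\sum_{m=0}^{M-1}\sqrt{(m+1)(M-m)}\;c^*_{m+1}c_m\qquad\text{and}\qquad J_-=J_+^*,
\]
and $\av{n_m}=\nu:=N/(M+1)\geq1/q$ for $0\leq m\leq M$. For $1\leq L\leq M$ define
\[
D_L(\mu)=\sum_j\bigl[(L-\lambda_j)_+-(L-\mu_j)_+\bigr].
\]
With $f''(L)=f(L+1)-2f(L)+f(L-1)$, the following hold on the support of $\Psi$:
\begin{equation}\label{eq:D}
D_L\geq0,\qquad\av{D_L}\leq L,\qquad \dG(f)=\sum_jf(\lambda_j)-\sum_{L=1}^{M-1}f''(L)D_L .
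\end{equation}
The first follows from (S) and $\sum_j(L-\mu_j)_+=\max_k(kL-\sum_{j\leq k}\mu_j)$. For the second, $\av{D_L}\leq L+L^2/2q-\nu L^2/2$. The third holds because $f(m)-\sum_Lf''(L)(L-m)_+$ is affine in $m$, and $d_N=0$.

We compare two unit vectors on the orbitals $q,\dots,M$. The first is the electron hole $\xi_N=\nu^{-1/2}c_0\Psi$. The second, $\chi_N$, is the normalized Laughlin vector of $N-1$ particles on its own sphere, of flux $M-q$, shifted by $q$ orbitals. On a cylinder these two vectors coincide. On the sphere, (F) with $k=1$ gives
\begin{equation}\label{eq:ell}
\xi_N=\ep{\ell_N/2}\chi_N,\qquad \ell_N=\dG(y)-{\rm const}_N,\qquad y(m)=\log\frac{m!}{(m-q)!},
\end{equation}
where we set $y(m)=0$ for $m<q$.

\begin{lemma}\label{lem:ent}
Uniformly in $N$, $\av{|\ell_N|}_{\xi_N}+\av{|\ell_N|}_{\chi_N}\leq C$.
\end{lemma}

By Jensen's inequality, $\av{\chi_N,\xi_N}\geq\ep{-C}$ follows. This is a form of the composite-boson order proposed in~\cite{GM,RH,Read}.

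\begin{proof}
We drop the subscript $N$. Since $\av{\ep{\ell}}_\chi=\av{\ep{-\ell}}_\xi=1$, we have $\av\ell_\chi\leq0\leq\av\ell_\xi$, and also $\av{\ell_+}_\chi\leq1$ and $\av{\ell_-}_\xi\leq1$. It therefore suffices to prove
\begin{equation}\label{eq:jeff}
\av{\dG(y)}_\xi-\av{\dG(y)}_\chi\leq C .
\end{equation}
Let $H_m=\sum_{i=1}^m1/i$. Put $f(m)=y(m)-qH_m$ for $m\geq q$, and extend $f$ so that it is affine on $[0,q+1]$. For $L>q$,
\[
f''(L)=\sum_{i=0}^{q-1}\log\bigl(1-(L-i)^{-2}\bigr)+\frac q{L(L+1)}\in[-CL^{-3},0].
\]
Apply~\eqref{eq:D} with the particle $\mu_1=0$ restored. We have $\av{D_L}_\chi\geq0$ and $\av{D_L}_\xi\leq\av{D_L}/\nu\leq qL$. So $f$ contributes at most $C\sum_LL^{-2}$ to~\eqref{eq:jeff}. As $\xi$ and $\chi$ have the same particle number, it remains to compare their expectations of $Y=\sum_m(H_m-H_{M+1})n_m$.

In $\chi$, each orbital $q,\dots,M$ has mean occupation $(N-1)/(M-q+1)$. Since $\sum_{m=0}^M(H_m-H_{M+1})=-(M+1)$,
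\begin{equation}\label{eq:Ychi}
\av Y_\chi=\frac{N-1}{M-q+1}\bigl[-(M+1)+q\log M+O(1)\bigr]=-N+\log N+O(1).
\end{equation}

For $\xi$ we pass to position space. The function $\Delta(z,z')=|z-z'|^2/[(1+|z|^2)(1+|z'|^2)]$ is rotation invariant. In orbital $m$, the variable $\Delta(0,z)$ has the law ${\rm Beta}(m+1,M-m+1)$, so its logarithm has mean $H_m-H_{M+1}$. Moreover, $|\xi|^2$ is the law $|\Psi|^2$ conditioned on $z_1=0$. Rotation and permutation invariance of $|\Psi|^2$ give
\[
\av Y_\xi=\Bigl\langle\sum_{j\geq2}\log\Delta(0,z_j)\Bigr\rangle_\xi=\frac2N\Bigl\langle\sum_{i<j}\log\Delta(z_i,z_j)\Bigr\rangle .
\]
We now use the classical bound on the logarithmic energy (cf.~\cite{Wagner}). The matrix with entries $\binom{N-1}{k}^{1/2}z_i^k(1+|z_i|^2)^{-(N-1)/2}$, $0\leq k<N$, has rows of unit length. By Hadamard's inequality and Stirling's formula,
\[
\sum_{i<j}\log\Delta(z_i,z_j)\leq-\sum_{k=0}^{N-1}\log\binom{N-1}k=-\frac{N^2}2+\frac N2\log N+O(N).
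\]
Hence $\av Y_\xi\leq-N+\log N+C$. The divergent terms match those of~\eqref{eq:Ychi}, which proves~\eqref{eq:jeff}.
\end{proof}

The second estimate controls hopping far from the puncture. Put $\beta_m=[(m+1)(M-m)_+/M]^{1/2}\leq\sqrt{m+1}$. For a real sequence $w$, define the skew-adjoint operators
\[
\sk[w]=\sum_{m\geq0}\beta_mw_m\bigl(|m+1\rangle\langle m|-|m\rangle\langle m+1|\bigr),\qquad K[w]=\dG(\sk[w]).
\]

\begin{lemma}\label{lem:tail}
Let $w_m=1/(m+1+R)$, where $R$ is an integer with $q\leq R\leq M$. Then $\|K[w]\Psi\|^2\leq CR^{-1/2}\log R$.
\end{lemma}

\begin{proof}
Let $X=\sum_mH_{m+R}\,n_m$, and let $B=\dG(b)$ with $b(m)=R/[(m+R)(m+R+1)]$. One-particle computations on the orbitals $0,\dots,M$ give
\[
K[w]=M^{-1/2}[X,J_++J_-],\qquad[J_-,[J_+,X]]=\dG(1)-(M+1+R)B .
\]
The vectors $J_\pm X\Psi$ are orthogonal and have equal norms, because $X\Psi$ has $J_z=0$. The double commutator has mean zero in $\Psi$. Therefore
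\begin{equation}\label{eq:cov}
\|K[w]\Psi\|^2=-\frac{2(M+1+R)}M\av{\tilde X\tilde B}\leq6\av{\tilde X_+\tilde B_-}+6\av{\tilde X_-\tilde B_+}.
\end{equation}

The function $b$ is convex, so~\eqref{eq:D} gives the pointwise bound $\tilde B\leq\sum_{L\geq1}Lb''(L)=b(0)\leq1/R$. Also $0\leq B\leq\sum_mb(m)\leq1$. Hence $\av{\tilde B_-^2}\leq\av{\tilde B_-}=\av{\tilde B_+}\leq1/R$.

Next let $X'=\sum_my(m+q)n_m$. Lemma~\ref{lem:ent}, applied with $N+1$ particles, gives
\[
\av{\ep{\tilde X'}}=\exp\bigl(-\av{\ell_{N+1}}_{\chi_{N+1}}\bigr)\leq C .
\]
Since $R\geq q$, the function $f(m)=y(m+q)-qH_{m+R}$ satisfies
\[
0\leq-f''(L)\leq q\bigl[L^{-2}-(L+R+1)^{-2}\bigr].
\]
By~\eqref{eq:D}, $\tilde X'-q\tilde X\geq-\sum_LL|f''(L)|\geq-C\log R$ pointwise. It follows that $\av{\tilde X_+^2}^{1/2}\leq C\log R$, and then $\av{\tilde X_-}=\av{\tilde X_+}\leq C\log R$. Insert these bounds into~\eqref{eq:cov}, using Cauchy--Schwarz for the first term.
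\end{proof}

%%%%%%%%%%%%%
\paragraph{Flux insertion as a M{\o}ller operator.}
Let $\omega$ be a planar Laughlin state. Let $(\caH,\Omega)$ be the GNS representation of its restriction to $\caA_+$, with charge $Q$, and let $\caM=\caA_+''$. Put $\theta=\tau^{-q}$, so that $\theta(c_j)=c_{j+q}$.

\begin{proposition}\label{prop:U}
We have $\ep{\iu\phi Q}\in\caM$ for all $\phi$, and $\caM$ contains an isometry $U$ with
\begin{equation}\label{eq:U}
UA=\theta(A)U\quad(A\in\caA_+),\qquad c_jU=0\quad(0\leq j<q),\qquad\ep{\iu\phi Q}U\ep{-\iu\phi Q}=\ep{-\iu\phi}U .
\end{equation}
\end{proposition}

Membership in $\caM$ means that these operators are strong limits of local observables. This is what allows us to pass to pure components. We obtain $U$ by removing an electron at a distant point and carrying the hole back to the origin. The limit is a M{\o}ller operator, as in the theory of return to equilibrium~\cite{Robinson}, with magnetic translations in place of time evolution.

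\begin{proof}
It is convenient to take all limits $N\to\infty$ at once. Fix a free ultrafilter along which $\omega_N\to\omega$. Let $\caK$ be the Hilbert space of bounded sequences in the Fock space over $\ell^2(\bbN_0)$, with the limiting inner product, modulo null sequences. Bounded sequences of operators act on $\caK$, and $\caA_+$ acts by constant sequences. Let $\Omega,\xi,\chi$ be the classes of $\Psi,\xi_N,\chi_N$. Then $\caH$ is the closure of $\caA_+\Omega$ in $\caK$, and $\xi=\sqrt q\,c_0\Omega$. We do not claim that $\chi\in\caH$.

Put $s_m=[(m+1-q)_+/(m+1)]^{1/2}$. The operator $K[1]$ generates rotations of the sphere with orbitals $0,\dots,M$. The operator $K[s]$ generates rotations of the smaller sphere, placed on the orbitals $q,\dots,M$. So $K[1]\Psi=0$ and $K[s]\chi_N=0$. For $x\in\bbR$, let $T_x$ and $G_x$ be the unitaries on $\caK$ defined by $\ep{xK[1]}$ and $\ep{xK[s]}$. They satisfy
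\[
T_x\Omega=\Omega,\qquad G_x\chi=\chi,\qquad[G_x,c_j]=0\quad(0\leq j<q).
\]
On $\ell^2(\bbN_0)$, let $S$ be the right shift, $\sn$ multiplication by $m$, and $\sa^*=S\sqrt{\sn+1}$. As $N\to\infty$,
\[
\sk[1]\to\sk:=\sa^*-\sa,\qquad\sk[s]\to\sk':=S^q\,\sk\,S^{*q}
\]
on finitely supported vectors. These form a core, so the one-particle groups converge strongly. Thus $T_x$ and $G_x$ implement the Bogoliubov automorphisms of $\caA_+$ given by $\ep{x\sk}$ and $\ep{x\sk'}$. The first is the magnetic translation, which we denote by $\sigma_x$. In particular, $T_x$ restricts to a strongly continuous group on $\caH$.

\emph{Step 1: $u(x)=G_xT_{-x}$ restricts to an element of $\caM$.}
Take $w$ from Lemma~\ref{lem:tail} and write $s=1+v-\frac q2w$. Then
\begin{equation}\label{eq:v}
|v_m|\leq\frac C{m+1},\qquad|v_{m+1}-v_m|\leq\frac C{(m+1)^2},\qquad|v_m|\leq\frac{CR}{(m+1)^2}.
\end{equation}
We use the Schatten norms $\|\cdot\|_p$ and the bound $\|\dG(\cdot)\|\leq\|\cdot\|_1$. For fixed $R$, the last inequality in~\eqref{eq:v} shows that $\sk[v]$ converges in trace norm as $N\to\infty$. By the Dyson series, $\ep{xK[1+v]}\ep{-xK[1]}$ then converges in norm to a unitary $u_R(x)\in\caA_+$, which is norm continuous in $x$. We claim that $u_R(x)\to u(x)$ strongly on $\caH$ as $R\to\infty$, locally uniformly in $x$.

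By Duhamel's formula,
\begin{equation}\label{eq:duh}
\bigl\|(\ep{xK[s]}-\ep{xK[1+v]})\Psi\bigr\|\leq\frac q2\,|x|\sup_{|t|\leq|x|}\bigl\|\dG\bigl(\ep{-t\sk[1+v]}\,\sk[w]\,\ep{t\sk[1+v]}\bigr)\Psi\bigr\| .
\end{equation}
Compare the one-particle operator on the right with $\sk_t=\ep{-t\sk[1]}\sk[w]\ep{t\sk[1]}$. Rotation invariance gives $\|\dG(\sk_t)\Psi\|=\|K[w]\Psi\|$. By a second use of Duhamel's formula and by H\"older's inequality, the two one-particle operators differ in trace norm by at most
\begin{equation}\label{eq:tr}
|t|\sup_{|t'|\leq|t|}\bigl\|[\sk[v],\sk_{t'}]\bigr\|_1
\leq|t|\,\bigl\|[\sk[v],\sk[w]]\bigr\|_1+2t^2\,\|\sk[v]\|_3\,\bigl\|[\sk[1],\sk[w]]\bigr\|_{3/2}.
\end{equation}
For any two real sequences $v,w$, the diagonal terms of the commutator cancel, leaving
\[
[\sk[v],\sk[w]]=\sum_m\beta_m\beta_{m+1}(v_{m+1}w_m-w_{m+1}v_m)\bigl(|m+2\rangle\langle m|-|m\rangle\langle m+2|\bigr).
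\]
By~\eqref{eq:v}, the three operators on the right of~\eqref{eq:tr} have entries bounded by $C/[(m+1)(m+R)]$, $C(m+1)^{-1/2}$ and $C/(m+R)$, respectively. Their norms are thus $O(R^{-1}\log R)$, $O(1)$ and $O(R^{-1/3})$, uniformly in $N$. Together with~\eqref{eq:duh} and Lemma~\ref{lem:tail}, this gives $u_R(x)\Omega\to u(x)\Omega$.

The one-particle unitaries that underlie $u_R(x)$ and $u(x)$ differ in norm by at most $\frac q2|x|\sup_N\|\sk[w]\|\leq C|x|R^{-1/2}$. Hence $u_R(x)Au_R(x)^*\to u(x)Au(x)^*$ in norm for $A\in\caA_+$, and the convergence extends to the vectors $A\Omega$. This proves the claim. It follows that $G_x=u(x)T_x$ restricts to a strongly continuous unitary group on $\caH$, and that $u(x)|_\caH\in\caM$.

\emph{Step 2: the M{\o}ller limit.}
Let $f\in\ell^2(\bbN_0)$ have finite support, and put $f_x=\ep{-x\sk}f$. From $\ep{x\sk}\sa\,\ep{-x\sk}=\sa-x$ we get, as $|x|\to\infty$,
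\begin{equation}\label{eq:far}
\|(\sa^*+x)f_x\|=O(1),\qquad\|(\sn-x^2)f_x\|=O(|x|).
\end{equation}
For $x>0$ we have $x(S+1)=S(x-\sqrt{\sn+1})+(\sa^*+x)$ and $|x-\sqrt{\sn+1}|\leq|x^2-\sn-1|/x$. So $(S+1)f_x\to0$ as $x\to+\infty$. Since $q$ is odd and $\ep{x\sk'}S^q=S^q\ep{x\sk}$, this gives $\ep{x\sk'}\ep{-x\sk}f\to-S^qf$. That is, $u(x)c_mu(x)^*\to-c_{m+q}$ in norm.

On $\caH$ define
\[
V_x=G_x\,c_0\,T_{-x}=u(x)\,\sigma_x(c_0)\in\caM,\qquad\text{where}\quad\sigma_x(c_0)=\ep{-x^2/2}\sum_m\frac{x^m}{\sqrt{m!}}\,c_m .
\]
The operator $\sigma_x(c_0)$ asymptotically anticommutes with each $c_m$ and $c_m^*$. The two minus signs cancel, so $\|V_xA-\theta(A)V_x\|\to0$ for $A\in\caA_+$. Let $E$ project onto the $G$-invariant vectors of $\caH$, and put $\eta=Ec_0\Omega$. Since $V_x\Omega=G_xc_0\Omega$, the mean ergodic theorem shows that the contractions $t^{-1}\int_0^tV_x\,\dd x$ converge strongly as $t\to\infty$. Their limit $V\in\caM$ is given by
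\begin{equation}\label{eq:V}
VA\Omega=\theta(A)\eta .
\end{equation}
This $V$ satisfies the three relations in~\eqref{eq:U}. The first is immediate. The second follows from $[G_x,c_j]=0$ and $c_jc_0\Omega=0$ for $0\leq j<q$, the latter by (F). The third holds for each $V_x$. In addition, $G_xVT_{-x}=V$. Hence $V^*V$ lies in the center of $\caM$ and commutes with $T_x$ and $Q$.

\emph{Step 3: $V$ is injective.}
Let $Z$ project onto $\ker V$, and put $\zeta=Z\xi$. The projection $Z$ is central and commutes with $T_x$, so by Step~1 it commutes with $G_x$. Thus $E\zeta=\sqrt q\,VZ\Omega=0$. As $\chi$ is $G$-invariant,
\begin{equation}\label{eq:orth}
\av{\chi,\zeta}=\av{\chi,E\zeta}=0 .
\end{equation}
For real $F\in C_c^\infty(\bbR)$, let $F(\ell)$ be the operator on $\caK$ defined by the sequence $F(\ell_N)$. We claim that
\begin{equation}\label{eq:claim}
\av{\xi,F(\ell)\zeta}=\av{\zeta,F(\ell)\zeta}.
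\end{equation}

Given $\varepsilon>0$, Kaplansky's density theorem and gauge averaging provide a self-adjoint gauge-invariant polynomial $A\in\caA_+$ with $\|(A-Z)\Omega\|<\varepsilon$. The same bound holds for $A_x=\sigma_x(A)$, because $Z$ commutes with $T_x$. Since $[A_x,c_0]\to0$, we have for large $x$
\[
\|A_x\zeta-\zeta\|\leq\|A_x\xi-\zeta\|\leq C\varepsilon .
\]
By~\eqref{eq:far}, $y(\sn)-2q\log|x|\to0$ in probability in each vector $\ep{x\sk}f$ with $f$ of finite support. So $\ep{\iu ty(\sn)}$ acts on all these vectors asymptotically as one common phase. That phase cancels in the gauge-invariant $A_x$, and $\|[A_x,\ep{\iu t\,\dG(y)}]\|\to0$ for each $t$. By Fourier inversion, $\|[A_x,F(\ell_N)]\|\to0$ uniformly in $N$. Hence $\av{\xi,F(\ell)A_x\zeta}-\av{A_x\xi,F(\ell)\zeta}\to0$. Letting $\varepsilon\to0$ proves~\eqref{eq:claim}.

Choose an increasing sequence $\iota_n\in C_c^\infty(\bbR;[0,1])$ with $\iota_n=1$ on $[-n,n]$, and put $F_n(t)=\ep{-t/2}\iota_n(t)$. By~\eqref{eq:ell} and Lemma~\ref{lem:ent}, $F_n(\ell)\xi=\iota_n(\ell)\chi\to\chi$ and $\iota_n(\ell)\xi\to\xi$. By~\eqref{eq:orth} and~\eqref{eq:claim}, the nonnegative increasing sequence $\av{\zeta,F_n(\ell)\zeta}$ tends to zero, so it vanishes identically. Then $\iota_n(\ell)\zeta=0$ for all $n$, and
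\[
\|\zeta\|^2=\av{\xi,\zeta}=\lim_n\av{\iota_n(\ell)\xi,\zeta}=0 .
\]

We have shown that $c_0Z\Omega=0$. Translating gives $\sigma_x(c_0)Z\Omega=0$ for all real $x$, so $c_mZ\Omega=0$ for all $m$. Thus $\|Z\Omega\|^2$ is at most the probability in $\omega$ that the orbitals $[0,L)$ are empty. On that event $D_L\geq L^2/2q$, so by~\eqref{eq:D} the probability is at most $2q/L$. As $L$ is arbitrary, $Z\Omega=0$. Since $Z$ is central and $\Omega$ is cyclic, $Z=0$.

In the polar decomposition $V=U|V|$, the factor $U\in\caM$ is therefore an isometry. It inherits~\eqref{eq:U}, because $|V|$ is central, commutes with $Q$ and has dense range.

\emph{Step 4: the charge.}
Let $O_\phi$ be the rotation about the origin, defined by the sequence $\exp[\iu\phi(\sum_mmn_m-NM/2)]$. It fixes $\Omega$ and $\xi$, preserves $\caH$, and normalizes $\caM$. We show that it also fixes $\eta$.

For $p=x\ep{\iu\phi}$ with $x\geq0$, put $\xi_p=O_\phi G_x\xi$. The vector $\xi_N$ has $J_z=0$ on the smaller sphere. So the overlap of two of its rotations depends only on the distance between the rotated poles. The functions $x\mapsto\av{\xi_N,\ep{xK[s]}\xi_N}$ are uniformly Lipschitz. Indeed, $K[s]c_0\Psi=c_0(K[v]-\frac q2K[w])\Psi$, which is bounded in $N$ when we take $R=q$. The rescaled spherical distances converge to Euclidean ones, and we obtain
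\[
\av{\xi_p,\xi_{p'}}=\kappa(|p-p'|),\qquad\kappa(x)=\av{\xi,G_x\xi}.
\]
By Bochner's theorem, $\kappa(|\cdot|)$ is the Fourier transform of a finite rotation-invariant measure on $\bbR^2$. The Bessel function $J_0$ vanishes at infinity, so $\kappa(x)$ has a limit $\kappa_\infty$ as $x\to\infty$. Averaging $p$ and $p'$ along two rays gives $\av{E\xi,O_\phi E\xi}=\kappa_\infty$ for every $\phi$, including $\phi=0$. Hence $O_\phi\eta=\eta$.

Now~\eqref{eq:V} and $O_\phi c_mO_\phi^*=\ep{-\iu m\phi}c_m$ give $O_\phi VO_\phi^*=V\ep{\iu q\phi Q}$. The left side lies in $\caM$. So for $Z'\in\caM'$ we have $V[\ep{\iu q\phi Q},Z']=0$. As $V$ is injective, $\ep{\iu q\phi Q}\in\caM''=\caM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Write $\Omega'$ for the GNS vector of a component $\omega'$. For $B\in\caA_+$ we have $\int\|B\Omega'\|\,P(\dd\omega')\leq\|B\Omega\|$. Consequently,
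\begin{equation}\label{eq:as}
\sum_n\|B_n\Omega\|<\infty\quad\Longrightarrow\quad\sum_n\|B_n\Omega'\|<\infty\quad\text{for $P$-almost every }\omega' .
\end{equation}
Fix $\phi$ with $\phi/\pi$ irrational. By Proposition~\ref{prop:U} and Kaplansky's theorem, there are sequences of contractions $W_n,U_n\in\caA_+$ that converge $*$-strongly to $\ep{\iu\phi Q}$ and $U$ on the separable space $\caH$. By gauge averaging, we may take each $U_n$ of charge $-1$. Each of the sequences
\[
W_n-1,\quad W_n^*\rho_\phi(A)W_n-A,\quad U_{n+1}-U_n,\quad U_n^*\theta(A)U_n-A,\quad c_jU_n\ \ (0\leq j<q)
\]
tends to zero on $\Omega$. After passing to a subsequence, \eqref{eq:as} applies to all of them, for all $A$ in a countable dense subset of $\caA_+$.

For almost every $\omega'$, the first two sequences give $\omega'\circ\rho_\phi=\omega'$. So $\omega'$ is gauge invariant, by continuity. The third shows that $\eta'=\lim_nU_n\Omega'$ exists, and this vector has charge $-1$. The last two give $\av{\eta',\theta(A)\eta'}=\omega'(A)$ for $A\in\caA_+$, and $c_j\eta'=0$ for $0\leq j<q$. Almost surely $\omega'(n_j)=0$ for all $j<0$, so $c_j\eta'=0$ for these $j$ as well. Thus $\eta'$ represents $\omega'\circ\tau^q$, and Lemma~\ref{lem:red} completes the proof.
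\end{proof}

%%%%%%%%%%%%%
\paragraph{Purity at filling $1/3$.}
Let $q=3$, and let $\sH$ be Haldane's pseudopotential on the sphere, namely the sum over all pairs of the projection onto pair spin $M-1$. The result of~\cite{Gap} that we use is the following: for all sufficiently large $N$,
\begin{equation}\label{eq:gap}
\sH\geq\tfrac1{25}\bigl(1-|\Psi\rangle\langle\Psi|\bigr)\qquad\text{on the $N$-particle space.}
\end{equation}
This will control the gauge-invariant observables, and Proposition~\ref{prop:U} will control the others.

\begin{proof}[Proof of Theorem~\ref{thm:third}]
We first construct the limiting dynamics by a Lieb--Robinson argument of the type used in~\cite{GNRS}. For $g\in SU(2)$, let $|g|$ be the angle by which $g$ moves the pole. Let $c_{g,i}$ annihilate the rotated orbital $g|i\rangle$, and put $n_{g,i}=c_{g,i}^*c_{g,i}$. The pair state $|0\rangle\wedge|1\rangle$ has spin $M-1$, so Schur's lemma gives
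\[
\sH=(2M-1)\int n_{g,0}\,n_{g,1}\,\dd g .
\]
Let $\sH^r$ be the part of this integral with $\sqrt M|g|\leq r$. Let $\alpha_t^N$ and $\alpha_t^{N,r}$ be the dynamics of $\sH$ and $\sH^r$, and put
\[
\delta(t,g)=\max_{i=0,1}\|\alpha^N_t(c_{g,i})-\alpha^{N,r}_t(c_{g,i})\| .
\]
The commutator $[n_{g',0}n_{g',1},c_{g,i}]$ is a sum of two cubic monomials in the $c_{g',j}$ and $c_{g',j}^*$, with coefficients $\pm\langle i|g^{-1}g'|j\rangle$. For $t\geq0$, the equations of motion therefore give
\[
\delta(t,g)\leq\int_0^t\!\!\int\Lambda(g^{-1}g')\bigl[\delta(t',g')+\mathbf 1(\sqrt M|g'|>r)\bigr]\dd g'\,\dd t',
\qquad\Lambda(g)=CM(1+M|g|^2)\cos^{M-2}\tfrac{|g|}2 .
\]
Negative times are treated in the same way. Since $\int\Lambda(g)\ep{\sqrt M|g|}\dd g\leq C$, Gronwall's lemma yields $\delta(t,g)\leq\ep{C|t|-r+\sqrt M|g|}$. Expanding $|m\rangle=(M+1)\int\langle0|g^{-1}|m\rangle\,g|0\rangle\,\dd g$, we obtain
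\[
\|\alpha_t^N(c_m)-\alpha_t^{N,r}(c_m)\|\leq C_m\,\ep{C|t|-r}
\]
uniformly in large $N$. For fixed $r$, the operator $\sH^r$ converges in norm as $N\to\infty$ to some $\sH^r_\infty\geq0$, and $\omega(\sH^r_\infty)=0$. Hence, for $A\in\caA_+$, $\alpha^N_t(A)$ converges in norm to a limit $\alpha_t(A)$. This limit is also the limit, as $r\to\infty$, of the dynamics generated by $\sH_\infty^r$.

Let $0\leq\omega'\leq\omega$. Then $\omega'(\sH_\infty^r)=0$ for all $r$, so $\omega'\circ\alpha_t=\omega'$. Choose $F\in L^1(\bbR)$ with $\int F=1$ whose Fourier transform vanishes outside $(-\frac1{25},\frac1{25})$. For a gauge-invariant polynomial $A$ and large $N$, \eqref{eq:gap} gives $\int F(t)\alpha_t^N(A)\Psi\,\dd t=\omega_N(A)\Psi$. So $\bar A=\int F(t)\alpha_t(A)\,\dd t$ satisfies $\bar A\Omega=\omega(A)\Omega$, and
\[
\omega'(A)=\omega'(\bar A)=\omega(A)\,\omega'(1).
\]
Finally, $\omega'=\av{\Omega,Z'\,\cdot\,\Omega}$ with $Z'\in\caM'$, and $Z'$ commutes with $\ep{\iu\phi Q}$ by Proposition~\ref{prop:U}. Thus $\omega'$ is gauge invariant, and $\omega'=\omega'(1)\,\omega$ on all observables. So $\omega$ is pure, and Theorem~\ref{thm:plane} applies to it directly.
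\end{proof}

%%%%%%%%%%%%%
\paragraph{Discussion.}
The period $q$ of the selection sectors and the pumped charge $1/q$ found in~\cite{BSSW} hold at every cylinder radius and in the infinite plane. The proof of Theorem~\ref{thm:plane} uses only squeezing, the factorization of an electron hole, rotation symmetry and a bound on the logarithmic energy. The index therefore has the same value in almost every pure component, also for those $q$ at which crystalline order is expected.

Several questions remain. We have not shown that the planar limit is unique, or that it is pure for any $q\geq5$, or that it agrees with limits of disk-shaped droplets. As in~\cite{BSSW}, the conductance here is defined by the pumped charge, and its equality with a Kubo coefficient is not addressed. An extension of Lemma~\ref{lem:ent} to Moore--Read and Read--Rezayi states would need a substitute for the logarithmic energy bound.

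\medskip
\noindent\textit{Data availability}---This work involves no data.

\end{document}
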